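\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[Periodic orbits in the planar restricted three-body problem]
{Infinitely many periodic orbits in the planar restricted three-body problem for all mass ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Restricted three-body problem, periodic orbits, contact volume, rotation number}

\begin{abstract}
We prove that for every mass ratio and every energy below the first critical value, both bounded components of the regularized planar circular restricted three-body problem carry infinitely many periodic orbits. The same holds for Hill's lunar problem. The proof rests on an inequality between the contact volume and the action and rotation number of a retrograde orbit, which no Reeb flow with finitely many periodic orbits can satisfy. For each mass ratio we also show that, with at most finitely many exceptional energies, this retrograde orbit is stable and the number of collision-free periodic orbits grows at least quadratically.
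\end{abstract}

\maketitle

\section{Introduction}

Below the first critical value, an energy hypersurface of the planar circular restricted three-body problem has two bounded components, one around each primary. Moser's regularization \cite{M} turns each of them into a closed manifold $\Sigma\cong\R P^3$. Poincar\'e \cite{P} formulated his last geometric theorem in order to find periodic orbits in this problem when the masses are no longer small. However, the theorem needs a return map which twists, and the twist has been verified in perturbative situations: when the other primary is very light \cite{P,B}, and when the energy is very negative \cite{Co,Ku}.

Contact geometry removes part of this difficulty. The flow on $\Sigma$ is a Reeb flow \cite{AFKP}. Cieliebak, Frauenfelder and van Koert \cite{CFK} showed that in the rotating Kepler problem it is even a Finsler geodesic flow, and Lee \cite{L} did the same for Hill's lunar problem. Global surfaces of section were constructed in \cite{AFFHK}. Liu and Salom\~ao obtained them at all energies below the first critical value for nearly equal masses \cite{LS1}, for Hill's problem \cite{LS2} and for small mass ratios \cite{LS3}. In these cases they also found infinitely many periodic orbits slightly \emph{above} the critical value, where a Lyapunov orbit is available. Below the critical value, a disk-like surface of section and Franks' theorem \cite{F} leave the alternative of two or infinitely many periodic orbits. This alternative is now known for all Reeb flows on $S^3$ and $\R P^3$ \cite{CHHL2}. Convexity cannot decide it, since Katok's Finsler spheres \cite{Ka} have only two closed geodesics. Our main result decides it for all parameters.

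\medskip\noindent
\textbf{Theorem~A:} \emph{For every mass ratio and every energy below the first critical value, each bounded component of the regularized planar circular restricted three-body problem carries infinitely many geometrically distinct periodic orbits. The same is true for the bounded component of Hill's lunar problem at every energy below the critical value.}
\medskip

Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CHHL1} proved that if a Reeb flow on $S^3$ has only two periodic orbits, then the action and rotation number of either orbit determine the contact volume $\Vol=\int\lambda\wedge d\lambda$, by the same formula as for an ellipsoid. We show that this formula always fails for the double cover of $\Sigma$. In the next statement, the rotation number counts the turns of the linearized flow in the plane of the radius and the radial momentum.

\medskip\noindent
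\textbf{Theorem~B:} \emph{Each component $\Sigma$ in Theorem~A contains a symmetric retrograde periodic orbit $\gamma$, projecting to a simple closed curve around the primary, whose action $T$ and rotation number $\rho$ satisfy}
$$
\frac34<\rho<1,\qquad \frac{2T^2}{\Vol(\Sigma)}<2\rho-1 .
$$

The periodic orbits in Theorem~A belong to the regularized flow, so some of them may pass through collisions. Outside a finite set of energies we can say more.

\medskip\noindent
\textbf{Theorem~C:} \emph{Fix a mass ratio and a primary, or consider Hill's problem. For all but finitely many energies below the first critical value, the orbit $\gamma$ is orbitally stable in $\Sigma$ and surrounded by invariant tori. At each such energy there is a constant $C>0$ such that, for all large $L$, at least $CL^2$ geometrically distinct collision-free periodic orbits in $\Sigma$ have period at most $L$.}
\medskip

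The idea of using the volume formula of \cite{CHHL1} to produce periodic orbits in celestial mechanics is taken from Hu, Liu, Ou, Qiao and Salom\~ao \cite{HLOQS}, who treated the spatial isosceles problem. There the distinguished orbit is an explicit Euler solution. In the restricted problem, retrograde orbits exist by Birkhoff's shooting argument \cite{B}, but they are not explicit; see \cite{JK} for validated computations. There is also a second difficulty. Let $m$ be the angular velocity of the frame in units of that of the retrograde orbit. To first order in $m$ the flow is of Katok's type. The twist of the rotating Kepler problem appears only at order $m^2$, which is also the order of the tidal force of the other primary. So the two effects have to be compared with explicit constants. We do this by Fourier analysis along the orbit and a one-sided estimate for the rotation number. No step requires a computer.

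Finally, \cite{CFK} raises the question of hyperbolic orbits below the first critical value. By Shibata's theorem \cite{S}, a nondegenerate Reeb flow on a closed three-manifold with at least three simple periodic orbits has a positive hyperbolic one. Thus Theorem~A yields a hyperbolic orbit on every nondegenerate $\Sigma$, though with no bound on its period.

\section{A family of Hamiltonians}\label{sec:family}

Let the primary inside $\Sigma$ have mass $1-\mu$ and the other one mass $\mu$. We allow all $\mu\in(0,1)$, so both components are covered. Translate position and momentum so that the primaries lie at $(0,0)$ and $(1,0)$. Up to a constant, the Hamiltonian becomes
$$
\frac{|p|^2}{2}+G-\frac{1-\mu}{|q|}-\mu\Big(\frac1{|q-(1,0)|}-1-q_1\Big),\qquad G=q_1p_2-q_2p_1 .
$$
Its first critical value is negative. Each negative energy equals $((1-\mu)/m)^{2/3}(m-\frac12)$ for a unique $m\in(0,\frac12)$, and $m$ increases with the energy. Put
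$$
\kappa^3=(1-\mu)m^2,\qquad \eta=\mu m^2,\qquad c=\tfrac12-m .
$$
Replace $(q,p)$ by $(\kappa q,\kappa p/m)$ and multiply the Hamiltonian by $m^2/\kappa^2$. This changes neither $\rho$ nor $T^2/\Vol$. With $q=re^{i\theta}$, we arrive at the level $H=-c$ of
\begin{equation}\label{H}
H=\frac{|p|^2}2-\frac1r+mG-w,\qquad w=\eta\sum_{n\ge2}\kappa^{n-2}r^nP_n(\theta)\quad(\kappa r<1).
\end{equation}
Here $P_n(\theta)$ is the $n$-th Legendre polynomial evaluated at $\cos\theta$. For $\mu=1$, that is $\kappa=0$ and $\eta=m^2$, this is Hill's lunar problem, rescaled from the energy $m^{-2/3}(m-\frac12)$. From now on $\mu\in(0,1]$.

We have $H=\frac12|p+imq|^2-\Omega$ with $\Omega=1/r+m^2r^2/2+w$. The first Lagrange point is the minimum $r=r_1$ of the convex function
$$
\Omega(r,0)=\frac1r+\frac{m^2r^2}2+\frac{\eta r^2}{1-\kappa r},\qquad 0<r<1/\kappa .
$$
The energy is below the first critical value when $c>\Omega(r_1,0)$. In the estimates we also allow equality. Set
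$$
\beta=\frac{\eta}{1-2\kappa},\qquad \delta=\min\Big\{m^{3/2},\frac1{45}\Big\}.
$$

\begin{lemma}\label{lem:par}
If $c\ge\Omega(r_1,0)$, then $r_1>1/c>2$ and
\begin{equation}\label{par}
3.55\,\delta\le m\le\tfrac18,\qquad \kappa\le\tfrac14,\qquad \eta\le m^2,\qquad \beta\le0.35\,\delta,\qquad \kappa\eta\le0.39\,m\delta .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $c>1/r_1$. Hence $2\kappa<1$, and the inequality of arithmetic and geometric means gives
$c\ge 1/r_1+(m^2/2+\beta)r_1^2\ge\frac32(m^2+2\beta)^{1/3}$. That is,
\begin{equation}\label{beta}
2\beta\le\tfrac1{27}(1-2m)^3-m^2 .
\end{equation}
The right hand side is decreasing and vanishes at $m=1/8$, so $m\le1/8$. With $\varepsilon^3=1-\mu$ we get $\kappa=\varepsilon m^{2/3}\le\varepsilon/4$. Moreover $\delta\le 45^{-1/3}m\le m/3.55$.

For $m\le0.08$ we use
$$
\beta\le \frac{1-\varepsilon^3}{1-\varepsilon/2}\,m^2\le1.2\,m^2\le\min\{0.34\,m^{3/2},\,0.00768\}.
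$$
For $m\ge0.08$ we have $\delta=1/45$, and \eqref{beta} gives $\beta\le0.007776<0.35/45$.

For $m\le0.09$ we use
$$
\kappa\eta/m=\varepsilon(1-\varepsilon^3)m^{5/3}\le0.473\,m^{5/3}\le\min\{0.32\,m^{3/2},\,0.0086\}.
$$
For $m\ge0.09$, \eqref{beta} gives $\beta\le0.00617$, so $\kappa\eta=\kappa(1-2\kappa)\beta\le\beta/8\le0.0086\,m$. Since $0.0086<0.39/45$, the lemma follows.
\end{proof}

Recall that $P_n(\theta)=\sum_{k=0}^nc_kc_{n-k}e^{i(n-2k)\theta}$ with $c_k=4^{-k}\binom{2k}{k}$. These coefficients are positive, at most $c_n$, and add up to $1$. In particular $P_2=(1+3\cos2\theta)/4$. Writing a bar for the mean over $\theta$, we read off:
\begin{itemize}
\item $|P_n|\le1$ and $\overline{P_n^2}\le11/32$ for $n\ge2$;
\item $\overline{P_2}=1/4$, $0<\overline{P_n}\le9/64$ for even $n\ge4$, and $\overline{P_n}=0$ for odd $n$;
\item $|\partial_\theta P_n|\le d_n$, where $d_2=3/2$, $d_3=9/4$ and $d_n=n$ for $n\ge4$;
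\item the coefficient of $\cos\theta$ in $P_n$ is $0$ for even $n$, $3/8$ for $n=3$, and at most $15/64$ for $n\ge5$.
\end{itemize}
Series like $w$ will be estimated by
\begin{equation}\label{sum}
\eta\sum_{n\ge2}\kappa^{n-2}a_n\le\beta\,\sup_{n\ge2}2^{2-n}a_n\qquad(a_n\ge0).
\end{equation}
In each application $2^{2-n}a_n$ is decreasing for $n\ge4$, so only $n=2,3,4$ need to be inspected.

Since $|P_n|\le1$, we have $\Omega(r_1,\theta)\le\Omega(r_1,0)$, and $\partial_r\Omega(r,\theta)\le\partial_r\Omega(r,0)<0$ for $r<r_1$. Thus the region bounded by $\Sigma$ is, up to a null set, $\{H\le-c,\ r<r_1\}$. We write its Lebesgue measure as $4\pi^2v$.

\begin{lemma}\label{lem:vol}
Let $B=(m^2+\eta/2)(1+4m)$ and $\vartheta=1-2m-2B$. Then $0<1/v\le\vartheta<1$.
\end{lemma}

\begin{proof}
The fiber over $q$ is a disk of area $2\pi\max\{\Omega-c,0\}$. We integrate over $r<1/c$ and use $\overline w\ge\eta r^2/4$. With $k=2m^2+\eta$ this gives
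$$
v\ge\int_0^{1/c}\Big(1-cr+\frac k4r^3\Big)dr=\frac{(1-2m)^3+k}{(1-2m)^4}.
$$
Since $k/(1-2m)\le4m^2$, we obtain
$$
\frac1v\le1-2m-\frac{k}{1-4m+8m^2}\le1-2m-k(1+4m)=\vartheta.\qedhere
$$
\end{proof}

\section{Polar coordinates}\label{sec:polar}

In Sections \ref{sec:polar}--\ref{sec:rot} we use only the inequalities \eqref{par}. They remain true if $\eta$ is decreased while $m$ and $\kappa$ are kept fixed, so we allow any $\eta\in[0,\mu m^2]$.

Put
$$
x=r-1,\qquad y=\la q,p\ra,\qquad D=G-1,\qquad V=r^2w,
$$
and introduce the time $s$ with $ds=dt/r$. Along an orbit, a prime denotes $d/ds$. The equation $H=-c$ reads
\begin{equation}\label{energy}
D\,(2+D+2mr^2)=2V-x^2-y^2,
\end{equation}
and on this level Hamilton's equations are
\begin{equation}\label{ode}
x'=y,\qquad y'=-x+F,\qquad \theta'=\Theta,\qquad\text{where}\quad F=V_r-2mrD,\quad \Theta=\frac Gr+mr .
\end{equation}
For $|x|,|y|<1/10$, equation \eqref{energy} has a unique solution $D>-1$. So $(x,y,\theta)$ are coordinates on a solid torus $\mathcal N\subset\Sigma$, on which $\Theta>0$. The system is invariant under the reflection $(x,y,\theta,s)\mapsto(x,-y,-\theta,-s)$.

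To separate the tidal terms from the quadratic ones, let
$$
Z=x^2+y^2+D^2,\qquad N=\frac{rZ}{1+mr^2},\qquad \Psi=\frac{V}{r(1+mr^2)},\qquad \Phi=V_r-2mr^2\Psi .
$$
Then \eqref{energy} gives
\begin{equation}\label{split}
D=r\Psi-\frac N{2r},\qquad F=\Phi+mN,\qquad \Theta=1+m-(1-m)x+\Psi+M,
\end{equation}
where $M=x^2/r-N/(2r^2)$ lies between $-Z/(2r)$ and $Z/r$.

We call $e_n$ the \emph{radial coefficients} of a series $\eta\sum_{n\ge2}\kappa^{n-2}e_n(r)P_n(\theta)$. For functions of $r$ alone, a prime denotes $d/dr$. The radial coefficients of $\Psi$ and $\Phi$ are
$$
g_n=\frac{r^{n+1}}{1+mr^2},\qquad f_n=nr^{n+1}+2g_n .
$$
We have $0\le g_n\le r^{n+1}$ and $0\le g_n'\le(n+1)r^n$, and the same bounds multiplied by $n+2$ hold for $f_n$. From $g_2'=r^2(3+mr^2)/(1+mr^2)^2$ and $g_2''=2r(3-mr^2)/(1+mr^2)^3$ we also get
\begin{equation}\label{f2}
0\le f_2(1)\le4,\qquad 10.9\le f_2'(1)\le12,\qquad 0\le f_2''\le24r .
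\end{equation}

\section{Nearly circular orbits}\label{sec:apriori}

Consider a periodic orbit in $\mathcal N$ along which $\theta$ increases by $2\pi$ in one period. Assume that it is symmetric, meaning that $x$ is even and $\theta$ is odd in $s$. Denote its period by $2\pi/\omega$, put $\varphi=\omega s$, and write
$$
x=\sum_{k\ge0}x_k\cos k\varphi,\qquad F=\sum_{k\ge0}F_k\cos k\varphi,\qquad \theta=\varphi+\psi,\qquad \psi=\sum_{k\ge1}\psi_k\sin k\varphi .
$$
By \eqref{ode},
\begin{equation}\label{fourier}
(1-k^2\omega^2)\,x_k=F_k .
\end{equation}
Let $\la f\ra$ be the mean of a function $f$ along the orbit with respect to $s$, and let $\|f\|=\la|f|^2\ra^{1/2}$. Set $R=F-\Phi(1,\varphi)$, where the arguments of $\Phi$ are $(r,\theta)$. We call the orbit \emph{admissible} if
\begin{equation}\label{adm}
1\le\omega\le1.14,\qquad |x_1|\le\delta,\qquad \|R\|\le\delta/6 .
\end{equation}

\begin{proposition}\label{prop:apriori}
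For an admissible orbit all inequalities in \eqref{adm} are strict, and $\omega\ge1+0.84\,m$.
\end{proposition}

The numbered estimates in the proof will be used again later.

\begin{proof}
\emph{Step 1: the size of the orbit.}
By \eqref{sum}, the mean of $\Phi(1,\varphi)$ lies in $[0,\beta]$, and its nonconstant part has norm at most $3\beta/\sqrt2$. Hence $-\delta/6\le x_0\le0.517\,\delta$, and $\sum_{k\ge2}F_k\cos k\varphi$ has norm at most $0.91\,\delta$. For $k\ge2$ and $j=0,1,2$, equation \eqref{fourier} gives $(k\omega)^j|x_k|\le k^j|F_k|/(k^2-1)$. Parseval's identity now yields
\begin{equation}\label{L2}
\|x\|^2\le0.86\,\delta^2,\qquad\|x-x_0\|\le0.77\,\delta,\qquad\|y\|^2\le1.02\,\delta^2,\qquad\|y'\|^2\le2.32\,\delta^2 .
\end{equation}
In particular $\|x\|\le0.93\,\delta$. Since $\sum_{k\ge2}(k^2-1)^{-2}<0.135$ and $\sum_{k\ge2}k^2(k^2-1)^{-2}<0.885$, the Cauchy--Schwarz inequality yields
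\begin{equation}\label{sup}
|x|\le2\delta,\qquad|y|\le2.36\,\delta,\qquad 0.955\le r\le1.045 .
\end{equation}
Suprema in $r$ are henceforth taken over this interval. By \eqref{sum} we have $|V|\le0.42\,\delta$, so \eqref{energy} gives $|D|(2+D)\le1.06\,\delta$. As $D>-1$, this implies first $|D|\le0.024$ and then
\begin{equation}\label{D}
|D|\le0.54\,\delta,\qquad Z\le9.9\,\delta^2,\qquad\la Z\ra\le2.18\,\delta^2,\qquad\|Z\|\le4.65\,\delta^2 .
\end{equation}
Consequently $\la N\ra\le2.28\,\delta^2$, $\|N\|\le4.86\,\delta^2$, $\|M\|\le0.11\,\delta$ and $-0.026\,\delta\le\la M\ra\le0.051\,\delta$.

\smallskip
\emph{Step 2: the phase.}
We have $\omega\psi_\varphi=\Theta-\la\Theta\ra$, so $\|\psi_\varphi\|\le0.88\,\delta+\|\Psi\|$ by \eqref{split}. Using $|\Psi|\le1.045^3\beta\le0.4\,\delta$, we get $\|\psi_\varphi\|\le0.03$. For every function $f$ of $\theta$ we have
\begin{equation}\label{change}
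\la f(\theta)(1+\psi_\varphi)\ra=\overline f .
\end{equation}
Applied to $f=P_n^2-\frac12$, this gives $\la P_n(\theta)^2\ra\le\frac{11}{32}+0.015<0.36$. Using this bound in place of $|P_n|\le1$, we obtain
\begin{equation}\label{phase}
\|P_n(\theta)\|\le0.6,\qquad\|\Psi\|\le0.24\,\delta,\qquad\|\psi\|\le\|\psi_\varphi\|\le1.12\,\delta .
\end{equation}
Let $E$ be a series with radial coefficients $e_n$. By \eqref{change},
$$
\la e_n(r)P_n\ra-e_n(1)\overline{P_n}=\la(e_n(r)-e_n(1))P_n\ra-e_n(1)\la P_n\psi_\varphi\ra .
$$
Together with \eqref{sum} and \eqref{phase} this gives
\begin{equation}\label{mean}
\Big|\la E\ra-\eta\sum_{n\ge2}\kappa^{n-2}e_n(1)\overline{P_n}\Big|\le0.21\,\delta^2\,\sup_{n\ge2}2^{2-n}\big(0.93\sup|e_n'|+1.12\,|e_n(1)|\big).
\end{equation}

\smallskip
\emph{Step 3: the frequency and the remainder.}
By \eqref{mean}, $\la\Psi\ra\ge-0.9\,\delta^2\ge-0.02\,\delta$. Hence
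\begin{equation}\label{omega}
\omega-1-m=-(1-m)x_0+\la\Psi\ra+\la M\ra
\end{equation}
lies between $-0.563\,\delta$ and $0.46\,\delta$. Therefore $1+0.84\,m\le\omega<1.14$.

By \eqref{sum} we have $|\Phi_r|\le12\cdot1.045^2\beta$ and $|\Phi_\theta(1,\cdot)|\le6\beta$. Thus
$$
\|R\|\le\beta\big(12\cdot1.045^2\,\|x\|+6\|\psi\|\big)+m\|N\|\le7.3\,\delta^2<\delta/6 .
$$

\smallskip
\emph{Step 4: the first harmonic.}
Here \eqref{fourier} has the small divisor $\omega^2-1$, so more care is needed. Write $[f]=2\la f\cos\varphi\ra$, and note that $|[f]|\le\min\{\sqrt2\|f\|,2\la|f|\ra\}$. Split
$$
F=\eta f_2(r)P_2(\theta)+\Phi^++mN,
$$
where $\Phi^+$ contains the terms with $n\ge3$.

By Taylor's formula and \eqref{f2},
$$
f_2(r)P_2(\theta)=f_2(1)P_2(\varphi)+f_2'(1)\,xP_2(\varphi)-\tfrac32f_2(1)\,\psi\sin2\varphi+R_2,
$$
with $|R_2|\le12.54\,x^2+18|x\psi|+6\psi^2$. Therefore
$$
[f_2(r)P_2(\theta)]=\tfrac58f_2'(1)x_1+\tfrac38f_2'(1)x_3-\tfrac34f_2(1)(\psi_1+\psi_3)+[R_2].
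$$
We have $|x_3|\le0.91\sqrt2\,\delta/8$, $|\psi_1+\psi_3|\le\sqrt{20/9}\,\|\psi_\varphi\|$ and $\la|R_2|\ra\le37.1\,\delta^2$. So the last three terms are bounded by $0.73\,\delta$, $5.01\,\delta$ and $1.65\,\delta$, with sum less than $7.4\,\delta$.

For the higher terms we use $\kappa\le1/4$ and find
\begin{align*}
|[\Phi^+(1,\varphi)]|&\le\kappa\eta\Big(\frac{15}8+\frac{15}{64}\sum_{n\ge5\text{ odd}}4^{3-n}(n+2)\Big)\le1.99\,\kappa\eta,\\
|\Phi^+_r|&\le\kappa\eta\sum_{n\ge3}4^{3-n}(n+2)(n+1)\,1.045^n\le36.8\,\kappa\eta,\\
|\Phi^+_\theta(1,\cdot)|&\le\kappa\eta\sum_{n\ge3}4^{3-n}(n+2)d_n\le20.6\,\kappa\eta .
\end{align*}
Hence, along the orbit,
$$
|[\Phi^+]|\le\kappa\eta\big(1.99+\sqrt2\,(36.8\|x\|+20.6\|\psi\|)\big)\le3.8\,\kappa\eta\le1.49\,m\delta .
$$
Finally $|[mN]|\le4.56\,m\delta^2\le0.11\,m\delta$.

The term $\frac58\eta f_2'(1)x_1$ in $F_1$ enlarges the small divisor. Indeed, \eqref{fourier} now gives
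$$
\big(\omega^2-1+\tfrac58f_2'(1)\eta\big)|x_1|\le(1.6\,m+7.4\,\eta)\,\delta .
$$
By Step 3, $\omega^2-1\ge1.68\,m+0.7\,m^2\ge1.68\,m+0.7\,\eta$. So the factor on the left is at least $1.68\,m+7.5\,\eta$, and $|x_1|<\delta$.
\end{proof}

We record one case of \eqref{mean}. Suppose that the radial coefficients of $E$ are dominated by those of $V_{rr}/2$, in the sense that
\begin{equation}\label{dom}
|e_n(1)|\le\tfrac12(n+2)(n+1),\qquad|e_n'(r)|\le\tfrac12(n+2)(n+1)n\,r^{n-1}.
\end{equation}
Then the supremum in \eqref{mean} is less than $21$, the largest bound being the one for $n=3$. Hence
\begin{equation}\label{mean2}
\Big|\la E\ra-\eta\sum_{n\ge2}\kappa^{n-2}e_n(1)\overline{P_n}\Big|\le4.5\,\delta^2 .
\end{equation}

\section{The rotation number}\label{sec:rot}

The rotation number of a periodic real linear system on $\C$ is the asymptotic number of turns per period of a nonzero solution.

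\begin{lemma}\label{lem:rot}
Let $A\colon\R\to\R$ and $b\colon\R\to\C$ be continuous with period $2\pi/\omega$, and suppose that
$$
\rho_0:=\frac{\la A\ra}\omega-\frac{2\|b\|^2}{\omega^2}
$$
lies in $[\frac34,1]$. Then the rotation number of $\zeta'=iA\zeta+b\bar\zeta$ is at least $\rho_0$.
\end{lemma}

\begin{proof}
The flow is $\zeta\mapsto u(s)\zeta+z(s)\bar\zeta$, where $u'=iAu+b\bar z$ and $|u|^2-|z|^2=1$. Write $u=e^{i\chi}\cosh\varrho$ with $\varrho=\operatorname{arsinh}|z|$ and $\chi(0)=0$. The function $\varrho$ is Lipschitz and $\varrho(0)=0$. The equation for $u$ gives, almost everywhere,
$$
(\varrho'\tanh\varrho)^2+(\chi'-A)^2=|b|^2\tanh^2\varrho .
$$
Hence
$$
|\chi'-A|\le\varrho\sqrt{|b|^2-\varrho'^2}\le\frac\omega8\varrho^2+\frac2\omega\big(|b|^2-\varrho'^2\big).
$$
On $[0,2\pi/\omega]$, Wirtinger's inequality for functions vanishing at one endpoint says that $\int\varrho'^2\ge(\omega/4)^2\int\varrho^2$. So after one period we have $\chi\ge2\pi\rho_0$.

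The period map acts on arguments by
$$
\alpha\mapsto\alpha+\chi+\operatorname{Arg}\big(1+(z/u)e^{-2i\alpha}\big).
$$
Its translation number $2\pi\rho$ differs from $\chi$ by less than $\pi/2$. It is nondecreasing in $\chi$ for fixed $z/u$, so after composing with a rotation we may assume $\chi=2\pi\rho_0\in[3\pi/2,2\pi]$. Then $\pi<2\pi\rho<5\pi/2$, and the trace of the period map is $2|u|\cos\chi\ge2\cos\chi\ge0$. If the trace is at least $2$, then $\rho$ is an integer, so $\rho=1$. Otherwise the trace equals $2\cos2\pi\rho$, and $\cos2\pi\rho\ge\cos\chi$ implies $\rho\ge\rho_0$.
\end{proof}

We linearize the flow along an admissible orbit, using the sections $\theta=\mathrm{const}$. Variations at fixed $\theta$ are denoted by a hat. They satisfy
$$
\hat x'=\hat y-x'\,\hat\Theta/\Theta,\qquad \hat y'=-\hat x+\hat F-y'\,\hat\Theta/\Theta .
$$
We define $\rho$ as the rotation number of $\zeta=\hat x-i\hat y$. The form $dp\wedge dq$ restricts to $r^{-1}dy\wedge dx$ on the sections, so $\zeta$ is a positively oriented coordinate.

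Differentiating \eqref{energy} and the definitions of $F$ and $\Theta$ gives
$$
r\Theta\,\hat G=y'\hat x-y\hat y,\qquad \hat F=(V_{rr}-2mD)\hat x-2mr\hat G,\qquad r\hat\Theta=\hat G+\Big(mr-\frac Gr\Big)\hat x .
$$
It follows that
\begin{align*}
|\zeta|^2(\arg\zeta)'&=\hat y\hat x'-\hat x\hat y'=\hat x^2+\hat y^2-\hat x\hat F+r\hat G\hat\Theta\\
&=\hat y^2+(1-V_{rr}+2mD-Ky')\,\hat x^2+Ky\,\hat x\hat y+\hat G^2,
\end{align*}
where
$$
K=\frac{G-3mr^2}{r(G+mr^2)}=\frac1r-\frac{4mr}{G+mr^2}.
$$
Thus $\alpha=\arg\zeta$ satisfies
\begin{equation}\label{angle}
\alpha'=A+\operatorname{Im}(be^{-2i\alpha})+\hat G^2/|\zeta|^2
\end{equation}
with continuous periodic functions $A$ and $b$ such that
\begin{equation}\label{A}
A=1-\tfrac12V_{rr}+mD-\tfrac12Ky',\qquad |b|^2=(A-1)^2+\tfrac14K^2y^2 .
\end{equation}

\begin{proposition}\label{prop:rot}
An admissible orbit satisfies $\frac34<\rho<1$ and
$$
\omega\rho\ge\la A\ra-11.6\,\delta^2,\qquad \tfrac12|\la Ky'\ra|\le1.4\,\delta^2 .
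$$
\end{proposition}

\begin{proof}
Since $1/r\le1+2.1\,\delta\le1+0.6\,m$, we have $0<K\le1/r-3mr/G\le1$. By \eqref{sum} and \eqref{phase}, $\|V_{rr}\|\le0.6\cdot12\cdot1.045^2\beta\le2.76\,\delta$. Hence
$$
\|b\|\le\tfrac12\Big(\|V_{rr}\|+2m\|D\|+\sqrt{\|y\|^2+\|y'\|^2}\Big)\le\tfrac12(2.76+0.14+1.83)\,\delta\le2.4\,\delta .
$$
In particular $|\la A\ra-1|\le2.4\,\delta\le0.68\,m$. Together with $1+0.84\,m\le\omega\le1.14$, this shows that the number $\rho_0$ of Lemma~\ref{lem:rot} lies in $(\frac34,1)$. The last term of \eqref{angle} is nonnegative. So comparison of scalar differential equations and Lemma~\ref{lem:rot} give $\rho\ge\rho_0$, which proves both lower bounds.

In the range \eqref{sup}, \eqref{D}, both partial derivatives of $r/(G+mr^2)$ are at most $1.1$ in absolute value. If $K_0$ is the value of $K$ at $r=G=1$, then
$$
\|K-K_0\|\le1.05\|x\|+0.55(\|x\|+\|D\|)\le1.8\,\delta .
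$$
Since $\la y'\ra=0$, the bound on $\la Ky'\ra$ follows from \eqref{L2}.

For the upper bound, \eqref{mean2} gives $\frac12\la V_{rr}\ra\ge-4.5\,\delta^2$, so $\la A\ra\le1+5.9\,\delta^2+0.54\,m\delta\le1+0.2\,\delta$. The last term of \eqref{angle} is at most $(y^2+y'^2)/G^2$, whose mean is at most $0.08\,\delta$. Therefore
$$
\omega\rho\le1+(0.2+2.4+0.08)\,\delta\le1+0.76\,m<\omega.\qedhere
$$
\end{proof}

We can now continue the circular orbit of the rotating Kepler problem all the way to the given value of $\eta$.

\begin{proposition}\label{prop:ex}
An admissible orbit exists for every $\eta\in[0,\mu m^2]$.
\end{proposition}

\begin{proof}
Consider the pairs $(a,\eta)$ for which the solution starting at $(x,y,\theta)=(a,0,0)$ stays in $\mathcal N$ until $\theta=\pi$. They form a relatively open set, on which the value $Y(a,\eta)$ of $y$ at $\theta=\pi$ is analytic. By reflection, the zeros of $Y$ are the symmetric periodic orbits considered in Section~\ref{sec:apriori}.

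Let $\mathcal S$ be the set of zeros whose orbits are admissible. It is compact, because \eqref{adm} is a closed condition and \eqref{sup} keeps these orbits in a compact part of $\mathcal N$. It is open in $Y^{-1}(0)$ by Proposition~\ref{prop:apriori}. If $\partial_aY$ vanished at a point of $\mathcal S$, reflection would produce a nonzero periodic solution of the linearized equation. Then $\rho$ would be an integer, contrary to Proposition~\ref{prop:rot}.

Hence $\mathcal S\to[0,\mu m^2]$ is a proper local homeomorphism. Its fiber over $\eta=0$ contains the circular orbit $x=y=0$, which has $\omega=1+m$ and $R=0$. So it is surjective.
\end{proof}

\section{Action and volume}

We return to $\eta=\mu m^2$ and assume $c>\Omega(r_1,0)$. By \cite{AFKP}, and by \cite{L} for Hill's problem, $\Sigma$ is fiberwise starshaped in Moser's $T^*S^2$. So the Liouville form $\lambda=-q\,dp$ restricts to a contact form on $\Sigma$, and its Reeb flow is a positive reparametrization of the regularized flow. By Stokes' theorem,
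\begin{equation}\label{stokes}
\Vol(\Sigma)=8\pi^2v .
\end{equation}

\begin{proof}[Proof of Theorem B]
Let $\gamma$ be an admissible orbit. It has $G>0$ and $\theta'>0$, so it is retrograde and projects to a simple closed curve around the origin. Its action is $T=\oint(y\,dr/r+G\,d\theta)$. By \eqref{energy} we have $rD\Theta=V+\frac12(D^2-x^2-y^2)$. Hence
$$
\tau:=\frac T{2\pi}=1+\frac J\omega,\qquad J=\Big\la\frac Vr+\frac{y^2-x^2+D^2}{2r}\Big\ra .
$$
As in \eqref{phase} we have $\|V/r\|\le0.24\,\delta$, so $|J|\le0.3\,\delta$. By \eqref{stokes} and Lemma~\ref{lem:vol}, $2T^2/\Vol(\Sigma)=\tau^2/v\le\vartheta\tau^2$. In view of Proposition~\ref{prop:rot}, it remains to show that
$$
\Delta:=\frac\omega2\big(2\rho-1-\vartheta\tau^2\big)=\omega\rho-(1-m-B)\,\omega-\vartheta J-\frac{\vartheta J^2}{2\omega}
$$
is positive. The same proposition and $\omega\ge1$ give
$$
\Delta\ge\la A\ra-(1-m)\omega-\vartheta J+B-11.7\,\delta^2 .
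$$

We insert \eqref{A} and \eqref{omega}, with $D=r\Psi-N/(2r)$ and $x_0=\la\Phi+mN\ra$. The function $N$ then appears with the positive coefficient
$$
\frac{1-m}{2r^2}+m(1-m)^2-\frac m{2r},
$$
and can be dropped. The term with $Ky'$ is at least $-1.4\,\delta^2$. The remaining quadratic terms are at least $-\la(x^2+\frac12y^2+\frac12D^2)/r\ra\ge-1.6\,\delta^2$. Thus
\begin{equation}\label{Delta}
\Delta\ge m^2+B-\la E\ra-14.7\,\delta^2,
\end{equation}
where $E$ collects all the tidal terms:
\begin{align*}
E&=\tfrac12V_{rr}-mr\Psi-(1-m)^2\Phi+(1-m)\Psi+\vartheta V/r\\
&=\tfrac12V_{rr}-(1-m)^2V_r+\Gamma\,\frac Vr,\qquad \Gamma(r)=\vartheta+\frac{1-m-mr+2m(1-m)^2r^2}{1+mr^2}.
\end{align*}
In the range \eqref{sup} the last fraction lies in $[0,1]$. Its numerator and denominator have derivatives in $[0,3.2\,m]$. So $0\le\Gamma\le2$ and $|\Gamma'|\le0.4$.

The radial coefficients of $E$ are
$$
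e_n=\tfrac12(n+2)(n+1)r^n-a_nr^{n+1},\qquad a_n=(1-m)^2(n+2)-\Gamma\in[1,n+2].
$$
Their derivatives are
$$
e_n'=\tfrac12(n+2)(n+1)n\,r^{n-1}-\big((n+1)a_n-r\Gamma'\big)r^n .
$$
Here the subtracted term lies between $0$ and twice the first term. So \eqref{dom} holds. Moreover $e_2(1)\le4+8m$, and
$$
\eta\sum_{n\ge3}\kappa^{n-2}e_n(1)\overline{P_n}\le\frac9{64}\kappa^2\eta\Big(15+\frac{28}{16}+\frac{45}{16^2}+\dots\Big)\le2.4\,\kappa^2\eta\le0.07\,m^2
$$
by \eqref{par}. Now \eqref{mean2} gives
$$
\la E\ra\le(1+2m)\eta+0.07\,m^2+4.5\,\delta^2 .
$$
We insert this and $B=m^2+4m^3+\eta/2+2m\eta$ into \eqref{Delta}. Using $\eta\le m^2$, $m^2\ge12.6\,\delta^2$ and $m^3\ge\delta^2$, we conclude that
$$
\Delta\ge1.93\,m^2-\tfrac12\eta+4m^3-19.2\,\delta^2\ge(18+4-19.2)\,\delta^2>0.\qedhere
$$
\end{proof}

Theorem~A follows by combining this with two results of Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu, which we state for the sphere. Neither requires nondegeneracy.

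\begin{theorem}[\cite{CHHL1,CHHL2}]\label{thm:ech}
A contact form on $S^3$ has either two or infinitely many simple Reeb orbits. If it has exactly two, then each of them satisfies $\phi=\mathcal T^2/\Vol(S^3)$, where $\mathcal T$ is its action and $\phi$ is its rotation number with respect to the Seifert framing.
\end{theorem}

\begin{proof}[Proof of Theorem A]
Lift $\lambda$ to the double cover $S^3\to\Sigma$. This is Levi-Civita's covering, obtained by taking a square root of $q$. Since $\gamma$ winds once around the origin, its preimage is a single simple Reeb orbit $\tilde\gamma$. This orbit has action $2T$, and rotation number $2\rho$ in the lifted framing. Its Seifert rotation number $\phi$ is therefore congruent to $2\rho$ modulo $1$.

Suppose that $\Sigma$ has only finitely many periodic orbits. Then so has $S^3$, and Theorem~\ref{thm:ech} gives
$$
\phi=\frac{(2T)^2}{2\Vol(\Sigma)}=\frac{2T^2}{\Vol(\Sigma)} .
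$$
By Theorem~B we have $0<\phi<2\rho-1<1$. So $\phi$ is not congruent to $2\rho$ modulo $1$, a contradiction.
\end{proof}

\section{Stability of the retrograde orbit}

For very negative energies, the twist near the retrograde orbit and the stability of this orbit go back to Conley \cite{Co} and Kummer \cite{Ku}. Since $\frac34<\rho<1$ excludes resonances of low order, the twist can be continued analytically up to the critical energy. We include the short asymptotic computation.

\begin{proof}[Proof of Theorem C]
Fix $\mu\in(0,1]$. The energies up to and including the first critical value correspond to an interval $0<m\le m_*$. The proof of Proposition~\ref{prop:ex}, with $m$ as the parameter, shows that the admissible orbits form a nonempty finite covering of this interval. Each sheet is an analytic family $\gamma_m$, and by nondegeneracy it extends analytically a little beyond $m_*$.

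The eigenvalues $e^{\pm2\pi i\rho}$ of the linearized return map are not roots of unity of order at most $4$. So the first Birkhoff twist coefficient $\sigma(m)$ of the return map is defined, and it is analytic on a neighborhood of $(0,m_*]$ in $(0,\infty)$. We claim that $\sigma(m)\ne0$ for all small $m$. It then follows that $\sigma$ has only finitely many zeros in $(0,m_*]$.

We use Poincar\'e's analytic canonical coordinates for the Kepler problem near the unit circular orbit. They consist of the square root $\Lambda$ of the semimajor axis, the mean longitude $l$, and a complex coordinate $u$ with $|u|^2=I:=\Lambda-G$, whose argument is the longitude of the pericenter. In these coordinates
$$
H=-\frac1{2\Lambda^2}+m(\Lambda-I)-\mu m^2r^2P_2+O(m^{8/3}).
$$
Here and below, error terms are uniform on a fixed neighborhood of the orbit, together with any fixed number of derivatives. Solving $H=m-\frac12$ gives
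$$
\Lambda=1+\frac{mI}{1+m}+m^2\Big(\frac32I^2+\mu\,r^2P_2\big|_{\Lambda=1}\Big)+O(m^{8/3}).
$$
Up to sign, this is the Hamiltonian of the flow in the $u$-plane with $l$ as time. So the return map is a rotation by the angle $\pm2\pi m/(1+m)$ composed with $\mathrm{id}+2\pi m^2X+O(m^{8/3})$. Here $X$ is, up to sign, the Hamiltonian vector field of the $l$-average of the bracket.

On a Kepler ellipse with $\Lambda=1$, the time average of $r^2$ is $1+\frac32e^2$, where $e^2=2I-I^2$. Hence the average of the bracket over both $l$ and $\arg u$ is
$$
\frac\mu4+\frac{3\mu}4I+\Big(\frac32-\frac{3\mu}8\Big)I^2 .
$$
By \eqref{sup} and \eqref{D}, the fixed point corresponding to $\gamma_m$ tends to $u=0$ as $m\to0$. The linear part at this point is conjugate to a rotation by a symplectic map $\mathrm{id}+O(m)$. The quadratic Taylor coefficients are $O(m^2)$. They enter $\sigma(m)$ quadratically, with divisors of order $m$, and so contribute $O(m^3)$. What remains is the resonant cubic coefficient, which is given to leading order by the $I^2$-term above. Thus
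$$
\sigma(m)=C_0\,m^2\Big(\frac32-\frac{3\mu}8+o(1)\Big)
$$
with a normalizing constant $C_0\ne0$. This proves the claim.

If $\sigma(m)\ne0$, Moser's twist theorem \cite{SM} shows that the fixed point is enclosed by arbitrarily small invariant circles with different rotation numbers. This gives the invariant tori and the stability. Fix two such circles. For every reduced fraction $j/k$ between their rotation numbers, the Poincar\'e--Birkhoff theorem gives a periodic point of minimal period $k$ and rotation number $j/k$ in the annulus between them. The corresponding orbits are geometrically distinct. They stay close to $\gamma_m$, so they avoid collisions and have period $O(k)$. The number of reduced fractions in a fixed open interval with denominator at most $k$ grows like a positive multiple of $k^2$, which completes the proof.
\end{proof}

We do not know whether exceptional energies in Theorem~C actually occur.

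\begin{thebibliography}{99}

\bibitem{AFFHK} P.~Albers, J.~Fish, U.~Frauenfelder, H.~Hofer, O.~van Koert, \emph{Global surfaces of section in the planar restricted 3-body problem}, Arch. Ration. Mech. Anal. \textbf{204} (2012), 273--284.

\bibitem{AFKP} P.~Albers, U.~Frauenfelder, O.~van Koert, G.~Paternain, \emph{Contact geometry of the restricted three-body problem}, Comm. Pure Appl. Math. \textbf{65} (2012), 229--263.

\bibitem{B} G.~D.~Birkhoff, \emph{The restricted problem of three bodies}, Rend. Circ. Mat. Palermo \textbf{39} (1915), 265--334.

\bibitem{CFK} K.~Cieliebak, U.~Frauenfelder, O.~van Koert, \emph{The Cartan geometry of the rotating Kepler problem}, arXiv:1110.1021.

\bibitem{Co} C.~Conley, \emph{On some new long periodic solutions of the plane restricted three body problem}, Comm. Pure Appl. Math. \textbf{16} (1963), 449--467.

\bibitem{CHHL1} D.~Cristofaro-Gardiner, U.~Hryniewicz, M.~Hutchings, H.~Liu, \emph{Contact three-manifolds with exactly two simple Reeb orbits}, Geom. Topol. \textbf{27} (2023), 3801--3831.

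\bibitem{CHHL2} D.~Cristofaro-Gardiner, U.~Hryniewicz, M.~Hutchings, H.~Liu, \emph{Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture}, arXiv:2310.07636.

\bibitem{F} J.~Franks, \emph{Geodesics on $S^2$ and periodic points of annulus homeomorphisms}, Invent. Math. \textbf{108} (1992), 403--418.

\bibitem{HLOQS} X.~Hu, L.~Liu, Y.~Ou, Z.~Qiao, P.~Salom\~ao, \emph{ECH constraints and twist dynamics in the spatial isosceles three-body problem}, arXiv:2602.24025.

\bibitem{JK} C.~Joung, O.~van Koert, \emph{Computational symplectic topology and symmetric orbits in the restricted three-body problem}, Nonlinearity \textbf{38} (2025).

\bibitem{Ka} A.~Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973), 539--576.

\bibitem{Ku} M.~Kummer, \emph{On the stability of Hill's solutions of the plane restricted three body problem}, Amer. J. Math. \textbf{101} (1979), 1333--1354.

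\bibitem{L} J.~Lee, \emph{Fiberwise convexity of Hill's lunar problem}, arXiv:1411.7573.

\bibitem{LS1} L.~Liu, P.~Salom\~ao, \emph{Finite energy foliations and global dynamics in the restricted three-body problem}, arXiv:2506.17867.

\bibitem{LS2} L.~Liu, P.~Salom\~ao, \emph{Birkhoff conjecture and finite energy foliations in Hill's lunar problem}, arXiv:2606.12912.

\bibitem{LS3} L.~Liu, P.~Salom\~ao, \emph{The dynamics through the first two Lagrange necks in the small-mass restricted three-body problem}, arXiv:2611.09034.

\bibitem{M} J.~Moser, \emph{Regularization of Kepler's problem and the averaging method on a manifold}, Comm. Pure Appl. Math. \textbf{23} (1970), 609--636.

\bibitem{P} H.~Poincar\'e, \emph{Sur un th\'eor\`eme de g\'eom\'etrie}, Rend. Circ. Mat. Palermo \textbf{33} (1912), 375--407.

\bibitem{S} T.~Shibata, \emph{Existence of a positive hyperbolic orbit in three-dimensional Reeb flows}, arXiv:2609.16176.

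\bibitem{SM} C.~L.~Siegel, J.~Moser, \emph{Lectures on Celestial Mechanics}, Springer (1971).

\end{thebibliography}
\end{document}
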